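\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Grass}{\mbox{\it Grass}}
\newcommand{\Kdot}{K_\bullet}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A sum of squares and the Shapiro conjecture]{Real Schubert calculus:
A sum of squares and the conjecture of Shapiro and Shapiro}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sottile showed that the conjecture of Shapiro and Shapiro for Schubert
hypersurfaces in one Grassmannian implies the conjecture for all Pieri
Schubert data in that and smaller Grassmannians.
We give a short proof which needs neither the hypothesis nor the
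restriction to Pieri data, and so also proves the reality and
transversality theorem of Mukhin, Tarasov, and Varchenko.
It consists of a dimension count in a space of matrices and one
function of a real variable whose derivative is a sum of squares.
\end{abstract}

\maketitle

\section{Introduction}

A problem in enumerative geometry with real data usually has some
solutions that are not real.
Boris Shapiro and Michael Shapiro proposed a large family of exceptions,
in which the data are flags osculating a rational normal curve.
Their conjecture for Grassmannians was set out by Sottile~\cite{So}.
Here is his Conjecture~3.1; the terms are recalled in
Section~\ref{sec:calculus}.

\begin{conj}[Shapiro--Shapiro]\label{conj}
Let $m,p>1$ and let $\alpha^\bullet=\alpha^1,\ldots,\alpha^n$ be Schubert
data for $\Grass(p,m+p)$.
If $\Kdot^1,\ldots,\Kdot^n$ osculate a real rational normal curve at
general real points, then
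\begin{equation}\label{eq:intersection}
  \Omega_{\alpha^1}\Kdot^1\cap\Omega_{\alpha^2}\Kdot^2\cap\cdots\cap
  \Omega_{\alpha^n}\Kdot^n
\end{equation}
consists of $d(m,p;\alpha^\bullet)$ distinct points, all real.
\end{conj}

The simplest case, in which every Schubert variety is a hypersurface,
asks for the $p$-planes that meet $mp$ osculating $m$-planes nontrivially.
The main theorem of~\cite{So} derives many other cases from this one.

\begin{thm}[{\cite[Theorem~3.3]{So}}]\label{thm:sottile}
Let $a,b>1$.
If the hypersurface case of Conjecture~\ref{conj} is true for
$(m,p)=(a,b)$, then Conjecture~\ref{conj} is true for all Pieri Schubert
data whenever $(m,p)\leq(a,b)$ or $(m,p)\leq(b,a)$ coordinatewise.
\end{thm}

We prove Theorem~\ref{thm:sottile} by establishing its conclusion
outright, for all Schubert data and all distinct real points.

\begin{thm}\label{thm:main}
Let $\alpha^\bullet$ be any Schubert data for $\Grass(p,m+p)$, and let
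$\Kdot^1,\ldots,\Kdot^n$ osculate a real rational normal curve at
distinct real points.
Then the intersection~\eqref{eq:intersection} is transverse and consists
of $d(m,p;\alpha^\bullet)$ real points.
\end{thm}

Theorem~\ref{thm:main} is due to Mukhin, Tarasov, and
Varchenko~\cite{MTV2}; only the proof is new.
Sottile's proof of Theorem~\ref{thm:sottile} passes between Grassmannians
by duality and projection, and then lets points of osculation collide.
It depends on theorems of Eisenbud and Harris~\cite{EH} on the dimension
of osculating intersections, on their limit cycles, and on generic
transversality for Pieri data.
Eremenko and Gabrielov~\cite{EG} proved Conjecture~\ref{conj} for $p=2$.
Reality for all $p$ was first obtained in~\cite{MTV1}, and transversality
in~\cite{MTV2}, by means of the Bethe ansatz, Fuchsian differential
equations, and representation theory.
Levinson and Purbhoo~\cite{LP} later proved reality, with some cases of
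transversality, by computing a topological degree through degenerations
to stable curves.
Karp and Purbhoo~\cite{KP} expressed the Pl\"ucker coordinates of the
solutions by commuting elements of the group algebra of the symmetric
group.

We use none of these results.
We examine a single solution $X$, without moving the flags.
Each Schubert condition gives a space of nilpotent matrices inside
$\Hom(\C^{m+p}/\ol X,X)$.
These spaces are linearly independent, so they span by a dimension count.
Taking traces then shows that $X=\ol X$, and at that point their
independence is the assertion of transversality.

The linear algebra here has precedents.
Describing tangent or conormal spaces to Schubert cells by maps
compatible with a flag is standard; see~\cite{Be06,Pu}, and~\cite{HY} for
a recent application to transversality for general flags.
Belkale~\cite{Be04} compared two solutions $X,Y$ of a Schubert problem
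through the map $X\to\C^{m+p}/Y$, and our trace argument is dual to this
idea with $Y=\ol X$.
Writing osculating flags as exponentials of a nilpotent matrix is also
familiar~\cite[\S4]{So}.
The new ingredient, to our knowledge, is the independence statement
(Lemma~\ref{lem:independent}) with its proof by the
identity~\eqref{eq:squares}.

Section~\ref{sec:schubert} deduces the theorems from
Lemma~\ref{lem:independent}, and Section~\ref{sec:squares} proves that
lemma.
We end with some remarks on the scope of the argument.

\tableofcontents

\section{Osculating Schubert problems}\label{sec:schubert}

\subsection{Schubert varieties}\label{sec:calculus}
Set $N:=m+p$.
Vectors in $\C^N$ are rows, and $N\times N$ matrices act on the right.
A bar denotes entrywise complex conjugation, and a subspace $X$ is
{\it real} if $X=\ol X$.

Let $\Kdot\colon 0=K_0\subset K_1\subset\cdots\subset K_N=\C^N$ be a
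complete flag.
A {\it Schubert condition} is a sequence
$\alpha\colon 1\leq\alpha_1<\cdots<\alpha_p\leq N$.
It defines a {\it Schubert variety} in the Grassmannian $\Grass(p,N)$ of
$p$-planes,
$$
 \Omega_\alpha\Kdot\ :=\
 \{X\mid \dim X\cap K_{N+1-\alpha_i}\geq p+1-i
 \ \mbox{ for } i=1,\ldots,p\},
$$
of codimension $|\alpha|:=\sum_i(\alpha_i-i)$.
Conditions $\alpha^1,\ldots,\alpha^n$ are {\it Schubert data} if
$\sum_j|\alpha^j|=mp$.
They are {\it Pieri} Schubert data if all but at most two have the form
$(1,\ldots,p-1,p+c)$.
The product of the corresponding Schubert classes is
$d(m,p;\alpha^\bullet)$ times the class of a point.

We need two textbook facts, valid for arbitrary flags
(see~\cite[\S9.4 and Appendix~B]{Fu}).
\begin{enumerate}
\item[(S1)]
 The orbits on $\Grass(p,N)$ of the group of invertible matrices
 preserving $\Kdot$ are the Schubert cells $\Omega^\circ_\beta\Kdot$.
 The variety $\Omega_\alpha\Kdot$ is the union of the cells with
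 $\beta\geq\alpha$ coordinatewise, and $\Omega^\circ_\alpha\Kdot$ is a
 smooth open subset of it.
\item[(S2)]
 If Schubert varieties for Schubert data $\alpha^\bullet$ meet
 transversally, then they meet in exactly $d(m,p;\alpha^\bullet)$ points.
\end{enumerate}

\subsection{Matrices that lower a flag}
Say that a matrix $\eta$ {\it lowers} $\Kdot$ if
$K_k\eta\subset K_{k-1}$ for $k=1,\ldots,N$.
Such a matrix is nilpotent, so its trace is zero.
For $p$-planes $X$ and $Y$, put
$$
 H(X,Y)\ :=\ \{\eta\mid \C^N\eta\subset X\ \mbox{ and }\ Y\eta=0\}
 \ \simeq\ \Hom(\C^N/Y,X),
$$
a vector space of dimension $mp$.

\begin{lem}\label{lem:count}
If $X,Y\in\Omega_\alpha\Kdot$, then the matrices in $H(X,Y)$ that lower
$\Kdot$ form a subspace of dimension at least $|\alpha|$.
\end{lem}

\noindent{\bf Proof. }
Choose a basis $x_p,\ldots,x_1$ of $X$, in that order, with
$x_i\in K_{N+1-\alpha_i}$.
For each $i$, let $\ell_i$ be a linear form vanishing on
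$Y+K_{N+1-\alpha_i}$.
As this subspace has dimension at most
$$
 p+(N+1-\alpha_i)-(p+1-i)\ =\ N-(\alpha_i-i),
$$
the form $\ell_i$ ranges over a space of dimension at least $\alpha_i-i$.
The map $v\mapsto\sum_i\ell_i(v)x_i$ lies in $H(X,Y)$ and determines the
$\ell_i$.
It lowers $\Kdot$: if $v\in K_k$ and $\ell_i(v)\neq0$, then
$k>N+1-\alpha_i$, so $x_i\in K_{k-1}$.
\qed\medskip

Let $J$ be the $N\times N$ matrix with entries $J_{k,k+1}=1$ and zeroes
elsewhere.
The rows of $e^{sJ}$ are the vector
$$
 \gamma(s)\ :=\ \Bigl(1,\ s,\ \frac{s^2}{2!},\ \ldots,\
 \frac{s^{N-1}}{(N-1)!}\Bigr)
$$
and its successive derivatives.
So the first $k$ rows span the $k$-plane $K_k(s)$ of the flag $\Kdot(s)$
{\it osculating} the rational normal curve $\gamma$ at $\gamma(s)$.
It follows that
\begin{equation}\label{eq:lower}
 \eta\mbox{ lowers }\Kdot(s)\quad\Longleftrightarrow\quad
 e^{sJ}\eta\,e^{-sJ}\mbox{ is strictly lower triangular.}
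\end{equation}

The next lemma, proved in Section~\ref{sec:squares}, is the heart of the
argument.

\begin{lem}\label{lem:independent}
Let $s_1<\cdots<s_n$ be real, and let $\eta_1,\ldots,\eta_n$ be complex
matrices such that $\eta_j$ lowers $\Kdot(s_j)$ and
$\eta_i\,\ol{\eta_j}=0$ for all $i,j$.
If $\eta_1+\cdots+\eta_n=0$, then every $\eta_j$ is zero.
\end{lem}

\subsection{Reality and transversality}\mbox{}\medskip

\noindent{\bf Proof of Theorems~\ref{thm:sottile} and~\ref{thm:main}. }
It suffices to prove Theorem~\ref{thm:main}.
Reparameterize the curve over ${\mathbb R}$ so that no point of osculation
is at infinity.
After a real change of basis and a reordering, we have
$\Kdot^j=\Kdot(s_j)$ with $s_1<\cdots<s_n$ real.

Let $X$ be a point of~\eqref{eq:intersection}.
For each $j$, it lies in a cell $\Omega^\circ_{\beta^j}\Kdot^j$ with
$\beta^j\geq\alpha^j$.
Since the flags are real, $\ol X\in\Omega_{\beta^j}\Kdot^j$ as well.
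Let $H_j$ be the space of matrices in $H:=H(X,\ol X)$ that lower
$\Kdot^j$.
If $\eta,\zeta\in H$, then $\eta$ has image in $X$ and $\ol\zeta$ kills
$X$, so $\eta\,\ol\zeta=0$.
Hence the sum of the $H_j$ is direct, by Lemma~\ref{lem:independent}.
With Lemma~\ref{lem:count}, this gives
\begin{equation}\label{eq:count}
 mp\ \geq\ \sum_j\dim H_j\ \geq\ \sum_j|\beta^j|
   \ \geq\ \sum_j|\alpha^j|\ =\ mp.
\end{equation}
Therefore $\beta^j=\alpha^j$ for every $j$, and
\begin{equation}\label{eq:direct}
 H\ =\ H_1\oplus\cdots\oplus H_n.
\end{equation}

{\it The plane $X$ is real.}
By~\eqref{eq:direct}, every element of $H$ has trace zero.
If $X\neq\ol X$, choose $x\in X\setminus\ol X$ and a linear form $\ell$
vanishing on $\ol X$ with $\ell(x)=1$.
Then $v\mapsto\ell(v)x$ is an element of $H$ with trace $1$, a
contradiction.

{\it The intersection is transverse at $X$.}
Now $H=\Hom(\C^N/X,X)$ is dual to the tangent space $\Hom(X,\C^N/X)$ of
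the Grassmannian: the tangent vector to the path $Xe^{tM}$ at $t=0$ pairs
with $\eta\in H$ to give $\tr(M\eta)$.
As $\beta^j=\alpha^j$, fact (S1) shows that $\Omega_{\alpha^j}\Kdot^j$ is
smooth at $X$, and that its tangent vectors come from the matrices $M$
preserving $\Kdot^j$.
For such $M$ and for $\eta\in H_j$, the product $M\eta$ lowers $\Kdot^j$,
so $\tr(M\eta)=0$.
Thus a vector tangent to all $n$ Schubert varieties is annihilated by
every $H_j$, and is zero by~\eqref{eq:direct}.
Since the codimensions add up to $mp$, this is transversality.
The number of points is then given by (S2).
\qed

\section{A sum of squares}\label{sec:squares}

We will turn a relation $\eta_1+\cdots+\eta_n=0$ into a compactly
supported, piecewise smooth solution of $B'=[J,B]$ with
$B\ol B=\ol BB=0$.
A quadratic expression in $B$ is nondecreasing along such a solution.
The smallest size shows how this happens.

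\begin{ex}
Let $N=2$ and
$B=\left[\begin{smallmatrix}b_1&u\\w&b_2\end{smallmatrix}\right]$.
The equation $B'=[J,B]$ gives $u'=b_2-b_1$ and $b_1'=w=-b_2'$, while
$B\ol B=\ol BB=0$ gives $-u\ol w=|b_1|^2=|b_2|^2$.
So $Q:=u(\ol{b_2}-\ol{b_1})$ satisfies
$$
 Q'\ =\ |b_2-b_1|^2-2u\ol w\ =\ |b_1|^2+|b_2-b_1|^2+|b_2|^2.
$$
Moreover, a jump in the entry $w$ does not affect $Q$.
\end{ex}

\noindent{\bf Proof of Lemma~\ref{lem:independent}. }
For real $s\notin\{s_1,\ldots,s_n\}$, define
$$
 B(s)\ :=\ e^{sJ}\Bigl(\sum_{j\,:\,s_j<s}\eta_j\Bigr)e^{-sJ}.
$$
Then $B'=[J,B]$, and $B$ vanishes for $s<s_1$ and for $s>s_n$.
At $s_j$ it jumps by $\nu_j:=e^{s_jJ}\eta_je^{-s_jJ}$, which is strictly
lower triangular by~\eqref{eq:lower}.
The matrix $e^{sJ}$ is real, and
$\eta_i\ol{\eta_j}=\ol{\eta_i}\eta_j=0$ for all $i,j$.
Hence
\begin{equation}\label{eq:products}
 B\ol B\ =\ \ol BB\ =\ 0
 \qquad\mbox{and}\qquad
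 [B(s_j^-),\ol{\nu_j}]\ =\ 0,
\end{equation}
where $B(s_j^-)$ is the limit from the left.

Write $B=U+L$, with $U$ strictly upper triangular and $L$ lower
triangular, and let $b_1,\ldots,b_N$ be the diagonal entries of $B$.
For a matrix $M$, let $\sigma(M):=\sum_{k=1}^{N-1}M_{k,k+1}$ be the sum of
its superdiagonal entries.
Set
$$
 Q\ :=\ \sigma\bigl([U,\ol L]\bigr).
$$

{\it The function $Q$ extends continuously to ${\mathbb R}$.}
At $s_j$, the matrix $U$ is continuous and $L$ jumps by $\nu_j$.
So $Q$ jumps by
$$
 \sigma\bigl([U(s_j),\ol{\nu_j}]\bigr)\ =\
 \sigma\bigl([B(s_j^-),\ol{\nu_j}]\bigr)-
 \sigma\bigl([L(s_j^-),\ol{\nu_j}]\bigr).
$$
The first term on the right vanishes by~\eqref{eq:products}, and the
second because $[L(s_j^-),\ol{\nu_j}]$ is lower triangular.

{\it Away from the $s_j$, we have}
\begin{equation}\label{eq:squares}
 Q'\ =\ |b_1|^2+\sum_{k=1}^{N-1}|b_{k+1}-b_k|^2+|b_N|^2.
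\end{equation}
Indeed, for any matrix $M$,
\begin{equation}\label{eq:shift}
 [J,M]_{k,l}\ =\ M_{k+1,l}-M_{k,l-1},
\end{equation}
where entries with an index out of range are zero.
Thus the strictly upper triangular part of $[J,L]$ is the matrix $C$ with
$C_{k,k+1}=b_{k+1}-b_k$ and zeroes elsewhere, and $B'=[J,B]$ splits as
$$
 U'\ =\ [J,U]+C,\qquad L'\ =\ [J,L]-C.
$$
Put $P:=[U,\ol L]$.
By the product rule and the Jacobi identity,
$$
 P'\ =\ [J,P]+[C,\ol L]-[U,\ol C].
$$
We apply $\sigma$ to each of the three terms.
By~\eqref{eq:shift}, $\sigma([J,P])$ telescopes to $P_{NN}-P_{11}$.
The first column and the last row of $U$ are zero,
so~\eqref{eq:products} gives
$$
 P_{11}\ =\ \sum_{l>1}B_{1l}\,\ol{B_{l1}}\ =\ -|b_1|^2,
 \qquad
 P_{NN}\ =\ -\sum_{l<N}\ol{B_{Nl}}\,B_{lN}\ =\ |b_N|^2.
$$
Next, as $L$ is lower triangular,
$$
 [C,\ol L]_{k,k+1}\ =\ C_{k,k+1}\bigl(\ol{b_{k+1}}-\ol{b_k}\bigr)
 \ =\ |b_{k+1}-b_k|^2.
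$$
Finally, $\sigma([U,\ol C])=0$, since a product of two strictly upper
triangular matrices has zero superdiagonal.
This proves~\eqref{eq:squares}.

Now $Q$ is continuous and vanishes outside $[s_1,s_n]$, so
$\int_{\mathbb R}Q'(s)\,ds=0$.
By~\eqref{eq:squares}, all the $b_k$ vanish identically.
Equation~\eqref{eq:shift} turns $B'=[J,B]$ into
$$
 B_{k+1,l}\ =\ B_{k,l}'+B_{k,l-1}.
$$
Suppose that $l=1$ or that column $l-1$ of $L$ is identically zero.
Then $B_{k+1,l}=B'_{k,l}$ for $l\leq k<N$, and as $B_{l,l}=b_l=0$,
column $l$ of $L$ is identically zero too.
By induction, $L=0$.
Its jumps $\nu_j$ therefore vanish, and so do the $\eta_j$.
\qed

\section{Further remarks}

\subsection{Polynomial systems}
Conjectures~1.1 and~2.1 of~\cite{So} concern the equations for
hypersurface conditions in the chart of row spaces of matrices
$[I_p\ \,*\,]$, with every $s_j$ finite.
No solution lies outside this chart.
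To see this, add $\infty$ to the points of osculation, with the trivial
condition $(1,\ldots,p)$.
The equality $\beta^j=\alpha^j$ obtained from~\eqref{eq:count} says that
each solution lies in the dense cell of the flag osculating at $\infty$,
and that cell is the chart in question.
(The curve in~\cite{So} differs from $\gamma$ by a scaling of coordinates,
which preserves the chart.)
So Theorem~\ref{thm:main} gives those conjectures as stated.
It also contains the special cases in Theorems~2.3, 3.8, and~3.9
of~\cite{So}.

\subsection{Other flags and other flag manifolds}
The Grassmannian enters the proof through the equations
$\eta_i\ol{\eta_j}=0$.
On other flag manifolds, a product of two cotangent vectors at a point,
viewed as nilpotent matrices, need not vanish.
This is consistent with the failure of the conjecture
there~\cite[Counterexample~5.1]{So}.

We have not treated the variant for totally positive flags
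in~\cite[\S4]{So}.
There it is natural to replace $J$ by a matrix $J(s)$ with varying
positive superdiagonal entries, and our computation of $Q'$ uses that $J$
is constant.
\medskip

\noindent{\bf Question: }
Does Lemma~\ref{lem:independent} hold for the ordered sequences of real
flags in~\cite[Conjecture~4.1]{So}?
\medskip

For any real flags to which that lemma extends, the argument of
Section~\ref{sec:schubert} gives reality and transversality for all
Schubert data.

\end{document}
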